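\documentclass[aps,pra,a4paper,nofootinbib,10pt]{revtex4}
\usepackage{amsmath,amssymb,times,bbm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{pf}{\noindent{\it Proof.} }{\hfill$\square$\medskip}
\newenvironment{aside}{\begin{quote}\small}{\end{quote}}

\begin{document}

\title{\Large\sc Quantum communication through channels\\ of vanishing projective diameter}
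\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quantum channel has small diameter in Hilbert's projective metric if the probability of every event at its output is nearly independent of the input, in relative terms. We show that two uses of such a channel can nevertheless transmit quantum information almost perfectly. For every $n$ we construct a channel of projective diameter at most $2^{-n}$, with $O(n^2)$ output qubits, whose tensor square transmits $n$ qubits with error at most $2^{-n}$. Hence the projective diameter gives no dimension-independent bound on the classical, private or quantum capacity, and quantum local differential privacy can be lost entirely in two parallel uses. The same channel violates additivity of the minimum output R\'enyi entropy across orders: the min-entropy of every output is nearly maximal, while the tensor square has an output of relative rank at most $2^{-n}$. The construction rests on a Haagerup-type inequality for tensor products of free semicircular families that are twisted twice, in complementary bases.
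\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are many ways of saying that a quantum channel $T$ forgets its input. One of the strongest is that its \emph{projective diameter} $\Delta(T)$ is small, so that $T(\rho)\leq e^{\Delta(T)}T(\sigma)$ for all states $\rho,\sigma$. By Birkhoff's theorem \cite{Bir}, $T$ contracts Hilbert's projective metric by the factor $\tanh[\Delta(T)/4]$. Reeb, Kastoryano and Wolf \cite{RKW} brought this quantity into quantum information theory and proved that the same factor bounds the contraction of the trace distance and, for general cones, of base norms and negativities.

Information theory is mostly concerned with several uses of a channel, so one would like to know what $\Delta(T)$ says about $T\otimes T$. For classical channels the diameter is additive and bounds the capacity. For quantum channels an entangled input can strongly enhance one very unlikely outcome \cite{HW}, but this alone conveys almost no information. It leaves open whether a small diameter at least prevents communication.

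We show that it does not. For every $n\geq1$ we construct a channel $T$, with output dimension $d=2^{O(n^2)}$, such that
\begin{equation}\label{eq:flat}
(1-2^{-n-3})\,\frac{\1}{d}\;\leq\;T(\rho)\;\leq\;(1+2^{-n-3})\,\frac{\1}{d}\qquad\text{for all states }\rho ,
\end{equation}
and hence $\Delta(T)\leq2^{-n}$. It has the following properties (Theorem \ref{thm:main} and Corollary \ref{cor:main}).
\begin{itemize}
\item{\bf Quantum communication.} Two uses of $T$ transmit $n$ qubits with error at most $2^{-n}$ in diamond norm, without assistance or postselection. The Holevo information of $T$ is at most $2^{-n}$, while its quantum capacity is at least $n/2-1$.
\item{\bf Contraction coefficients.} The contraction coefficients of $T$ for Hilbert's metric and for the trace norm are below $2^{-n}$. Those of $T\otimes T$ are at least $1-2^{-n}$.
\item{\bf Privacy.} $T$ is $2^{-n}$-locally differentially private, whereas $T\otimes T$ reveals a suitably encoded message almost with certainty.
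\item{\bf Non-additivity across orders.} For \emph{all pairs} of R\'enyi orders $q,q'\in[0,\infty]$,
\begin{equation}\label{eq:cross}
H^{\min}_{q}(T\otimes T)\;\leq\;2H^{\min}_{q'}(T)-n+1 .
\end{equation}
\end{itemize}

The closest earlier results are the counterexamples to additivity of the minimum output entropy: Werner and Holevo \cite{WH} for large $q$, Hayden and Winter \cite{HW} for $q>1$, Cubitt et al.\ \cite{CHLMW} for $q$ near $0$, and Hastings \cite{Has} for $q=1$. Free probability and Haagerup's inequality \cite{Haa} were used for this purpose in \cite{BCN,Col,FHS}, and Collins and Youn \cite{CY} used products of free groups to treat regularized entropies in a commuting-operator setting. These works compare entropies of the same order. A violation at a fixed order, however large, does not give (\ref{eq:cross}). To prove (\ref{eq:flat}) one must control the largest eigenvalue of every output, while communication requires that the bulk of a two-copy output lie in a small subspace. To our knowledge, it was not known whether $H_1^{\min}(T\otimes T)<2H_\infty^{\min}(T)$ can occur at all. In the activation effects of \cite{SY,LWZG,SS}, a weak channel is helped by an erasure channel, which by itself carries a large amount of classical information. Here both factors satisfy (\ref{eq:flat}). Contraction in the presence of a reference system is studied in \cite{HGNW}. In our setting the only available reference is the output of a second, equally noisy channel.

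The main work is to find matrices $K_1,\ldots,K_B$ with two competing properties: every linear combination has operator norm comparable to the Euclidean norm of its coefficients, and yet the products $K_bK_c^*$ span only a tiny fraction of the possible $B^2$ dimensions. Tensor products of $r$ free families save a factor exponential in $r$ in the dimension, but lose a larger exponential factor in the norm. We deform the tensor product so that the saving is kept and the loss becomes linear in $r$.

Section \ref{sec:basic} fixes notation. Section \ref{sec:signs} provides the random signs used in the deformation, and Section \ref{sec:twist} constructs the matrices. Section \ref{sec:diam} turns them into channels of small diameter. Section \ref{sec:op} contains the communication protocol and its consequences. Section \ref{sec:concl} lists limitations and open questions.

\begin{aside}
Indented paragraphs give motivation and interpretation. The proofs do not depend on them.
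\end{aside}

\section{Basic concepts}\label{sec:basic}

We write $\cM_d$ for the complex $d\times d$ matrices. The operator, Hilbert--Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$. On a Hilbert space, $\|\cdot\|$ is the Hilbert space norm. The logarithm $\log$ is binary and $[m]=\{1,\ldots,m\}$. A \emph{channel} is a completely positive trace-preserving map between matrix algebras, and $\bar T$ is the channel with complex conjugate Kraus operators.

For positive definite $\rho,\sigma$ let $\sup(\rho/\sigma)=\inf\{\lambda\,|\,\rho\leq\lambda\sigma\}$. Hilbert's projective metric is $\mathfrak h(\rho,\sigma)=\ln[\sup(\rho/\sigma)\sup(\sigma/\rho)]$. The same formula applies to singular states and gives $\infty$ if their supports differ. The projective diameter $\Delta(T)$ is the supremum of $\mathfrak h(T(\rho),T(\sigma))$ over all states. If $T$ has output dimension $d$ and $x\leq1/2$, then
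\begin{equation}\label{eq:diam}
\|d\,T(\rho)-\1\|\leq x\ \text{ for all states }\rho\quad\Longrightarrow\quad\Delta(T)\leq2\ln\frac{1+x}{1-x}\leq8x .
\end{equation}
The trace-norm contraction coefficient satisfies \cite{RKW}
\begin{equation}\label{eq:RKW}
\eta_1(T)=\frac12\sup_{\rho,\sigma}\|T(\rho)-T(\sigma)\|_1\;\leq\;\tanh\frac{\Delta(T)}4 .
\end{equation}
The R\'enyi entropy $H_q(\rho)$ is non-increasing in $q$, with $H_0(\rho)=\log\rank\rho$ and $H_\infty(\rho)=-\log\|\rho\|$. We put $H_q^{\min}(T)=\min_\rho H_q(T(\rho))$.

For an integer $p\geq4$ let $A=\Z_p^2$ be the discrete phase space. Let $W_z$, $z\in A$, be the Weyl (shift and clock) unitaries on $\C^p$, and let $\alpha_z(M)=W_zMW_z^*$. Then $\alpha$ is an action of $A$ on $\cM_p$, and
\begin{equation}\label{eq:twirl}
\sum_{z\in A}\alpha_z(M)=p\tr[M]\,\1 .
\end{equation}
In particular, only scalars are invariant. Moreover $\alpha_z(W_k)=\chi_k(z)W_k$, where $\chi_k$ runs through all characters of $A$ as $k$ runs through $A$.

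Let $\ell_z$, $z\in A$, be the creation operators on the full Fock space $\mathcal F$ over $\C^A$, so that $\ell_z^*\ell_w=\delta_{zw}\1$. The operators $s_z=\ell_z+\ell_z^*$ form a \emph{free semicircular family}. For a unit vector $\xi$ we have $\sum_z\|\ell_z\xi\|^2=p^2$ and $\sum_z\|\ell_z^*\xi\|^2\leq1$. The triangle inequality therefore gives
\begin{equation}\label{eq:sumsq}
(p-1)^2\,\1\;\leq\;\sum_zs_z^2\;\leq\;4p^2\,\1 .
\end{equation}
The unital C$^*$-algebra generated by the $s_z$ is exact, being contained in a Cuntz--Toeplitz algebra. So are its minimal tensor powers, tensored with any matrix algebra. The only deep result needed for the construction is the following consequence of the strong convergence of independent GUE matrices \cite[Theorem 9.1]{HT}.

\begin{theorem}[Haagerup--Thorbj{\o}rnsen]\label{thm:HT}
Let $\mathcal A$ be a unital exact C$^*$-algebra, let $P_1,\ldots,P_m$ be non-commutative polynomials with coefficients in $\mathcal A$, and let $\varepsilon>0$. Then there are Hermitian matrices $c=(c_z)_{z\in A}$ of a common size such that $\big|\,\|P_i(c)\|-\|P_i(s)\|\,\big|\leq\varepsilon$ for all $i$. The norms are those of the minimal tensor products.
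\end{theorem}

\section{Sign functions on phase space}\label{sec:signs}

\begin{definition}[Mixing signs]
A function $\sigma:A\to\{\pm1\}$ is \emph{$\delta$-mixing} if, for all characters $\chi$ of $A$ and all $M_1,\ldots,M_4\in\cM_p$,
\begin{equation}\label{eq:mix}
\Big|\sum_{t\in A}\sigma(t)\chi(t)\tr\big[M_1\alpha_t(M_2)M_3\alpha_t(M_4)\big]\Big|\;\leq\;\delta\,p\prod_{i=1}^4\|M_i\|_2 .
\end{equation}
\end{definition}

By (\ref{eq:twirl}) and the Cauchy--Schwarz inequality, every $\sigma$ is $1$-mixing. We need $\delta\to0$. There are only $p^2$ signs but $4p^2$ complex parameters in (\ref{eq:mix}), so a plain net argument does not suffice. We factorize the $M_i$ and use Gaussian smoothing, a method known as the PAC-Bayesian argument; see \cite{Zhi,AA} for its use with random tensors.

\begin{proposition}[Random signs are mixing]\label{prop:mix}
Let the $\sigma(t)$, $t\in A$, be independent uniform signs. With probability at least $1-p^6e^{-2p^{3/4}}$, the function $\sigma$ is $\delta_p$-mixing, where $\delta_p=24\,p^{-1/8}(1+\ln p)^2$.
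\end{proposition}

\begin{pf}
Fix $\chi$ and $k_1,\ldots,k_4\in[p]$. Consider tuples $x=(u_i,v_i)_{i=1}^4$ of $p\times k_i$ matrices, with $\|x\|^2=\sum_i(\|u_i\|_2^2+\|v_i\|_2^2)$. Put
\[
Z_1=v_1^*W_tu_2,\quad Z_2=v_2^*W_t^*u_3,\quad Z_3=v_3^*W_tu_4,\quad Z_4=v_4^*W_t^*u_1,\qquad
\gamma_t(x)={\rm Re}\big(\chi(t)\tr[Z_1Z_2Z_3Z_4]\big).
\]
The trace is that in (\ref{eq:mix}) for $M_i=u_iv_i^*$. Call $x$ \emph{isometric} if all $u_i,v_i$ are isometries. In that case the $Z_i$ are contractions, and (\ref{eq:twirl}) gives, with indices modulo $4$,
\begin{equation}\label{eq:Zsum}
\sum_t\|Z_i\|_2^2=p\,k_ik_{i+1}.
\end{equation}
The argument below is invariant under cyclic relabelling, so we assume $k_4=\max_ik_i$.

\emph{Step 1: a variance bound.} Let $\beta=2p^{3/4}$. Let $g$ be a tuple of the same shape as $x$ whose entries are independent circularly symmetric complex Gaussians of variance $1/\beta$. As $\gamma_t$ is real-linear in each of its eight arguments, $\Ex\gamma_t(x+g)=\gamma_t(x)$. We claim that for isometric $x$,
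\begin{equation}\label{eq:var}
\sum_t\Ex\,\gamma_t(x+g)^2\;\leq\;V:=16\,p\,k_1k_2k_3 .
\end{equation}
For fixed $t$, passing from $x$ to $x+g$ replaces $Z_i$ by $Z_i+G_i$. The four matrices $G_i$ are independent and centered. Expanding the product that defines $Z_i$ shows that the entries of $G_i$ are uncorrelated, with variance
\[
\kappa=2/\beta+p/\beta^2\leq p^{-1/2}.
\]
Thus $\Ex|\tr[G_iX]|^2=\kappa\|X\|_2^2$ and $\Ex\|XG_iY\|_2^2=\kappa\|X\|_2^2\|Y\|_2^2$ for fixed $X,Y$.

View $Z_i$ as the edge joining the vertices $i$ and $i+1$ of a $4$-cycle. Then $\Ex|\tr\prod_i(Z_i+G_i)|^2$ is a sum of $16$ terms, indexed by the set $I$ of edges on which $G_i$ is chosen. The term for $I=\emptyset$ is $|\tr[Z_1Z_2Z_3Z_4]|^2\leq\|Z_1\|_2^2\,k_3$. For $I\neq\emptyset$, deleting $I$ cuts the cycle into paths. The term equals $\kappa^{|I|}$ times the product of the weights of these paths, where the weight of a path is the squared Hilbert--Schmidt norm of the product of the $Z_i$ along it, and an isolated vertex $i$ has weight $k_i$.

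The weight of a path is at most $k_i$ for each of its vertices $i$, and at most $\|Z_i\|_2^2$ for each of its edges $i$. If vertex $4$ is isolated, then $3,4\in I$, and we discard the factor $\kappa^2k_4\leq1$. All remaining paths meet $\{1,2,3\}$. Hence the term is at most
\[
\|Z_1\|_2^2\,k_3\ \text{ if }1\notin I,\qquad
\|Z_2\|_2^2\,k_1\ \text{ if }2\notin I,\qquad
\kappa^2k_1k_2k_3\ \text{ if }1,2\in I .
\]
In each case the sum over the $p^2$ values of $t$ is at most $p\,k_1k_2k_3$, by (\ref{eq:Zsum}) or by $\kappa^2\leq1/p$. This proves (\ref{eq:var}).

\emph{Step 2: partial isometries.} Let $\lambda=(18\beta k_4/V)^{1/2}$ and
\[
\Psi(y)=\lambda\sum_t\sigma(t)\gamma_t(y)-\frac{\lambda^2}2\sum_t\gamma_t(y)^2 .
\]
Since $\cosh a\leq e^{a^2/2}$, we have $\Ex_\sigma e^{\Psi(y)}\leq1$ for every $y$. By Markov's inequality, $\Ex_ge^{\Psi(g)}\leq e^\beta$ except with probability $e^{-\beta}$ over $\sigma$. On this event, a shift of the Gaussian measure and Jensen's inequality give, for all $x$ simultaneously,
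\[
e^\beta\;\geq\;\Ex_g\exp\big(\Psi(x+g)-\beta\|x+g\|^2+\beta\|g\|^2\big)\;\geq\;\exp\big(\Ex_g\Psi(x+g)-\beta\|x\|^2\big).
\]
For isometric $x$ we have $\|x\|^2\leq8k_4$. Together with (\ref{eq:var}) this yields
\[
\sum_t\sigma(t)\gamma_t(x)\;\leq\;\frac{\lambda V}2+\frac{9\beta k_4}\lambda\;=\;24\,p^{7/8}\sqrt{k_1k_2k_3k_4}.
\]
A phase can be absorbed in $u_1$. Taking a union bound over the $p^6$ choices of $\chi$ and of the ranks, we obtain (\ref{eq:mix}) with constant $24p^{-1/8}$ for all partial isometries $M_i$.

\emph{Step 3: general matrices.} A matrix with singular values $\mu_1\geq\dots\geq\mu_p$ can be written as $M=\sum_k(\mu_k-\mu_{k+1})J_k$, where $\mu_{p+1}=0$ and $J_k$ is a partial isometry of rank $k$. Here
\[
\sum_k(\mu_k-\mu_{k+1})\|J_k\|_2=\sum_k\mu_k\big(\sqrt k-\sqrt{k-1}\big)\leq\sum_k\frac{\mu_k}{\sqrt k}\leq\sqrt{1+\ln p}\;\|M\|_2 .
\]
Expanding all four matrices in this way completes the proof.
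\end{pf}

From now on $r$ is a sufficiently large integer, and
\begin{equation}\label{eq:param}
p=2^{50r},\qquad\delta=54^{-r}.
\end{equation}
Since $2^{50/8}>54$, we have $\delta_p\leq\delta$ for large $r$.

\begin{corollary}[Simultaneous mixing]\label{cor:signs}
There are functions $f_{ab}:A\to\{\pm1\}$, for distinct $a,b\in[2r]$, with $f_{ba}(t)=f_{ab}(-t)$ and the following property. For all disjoint non-empty $E,F\subset[2r]$ and all $\bx\in A^E$, $\by\in A^F$, the function
\[
t\;\mapsto\prod_{a\in E,\,b\in F}f_{ab}(x_a-y_b+t)
\]
is $\delta$-mixing.
\end{corollary}

\begin{pf}
Choose all values $f_{ab}(t)$ with $a<b$ independently and uniformly. Each of the displayed functions then has independent uniform values. There are at most $(1+2p^2)^{2r}\leq p^{6r}$ of them, and $p^{6r+6}e^{-2p^{3/4}}<1$.
\end{pf}

\section{Twisted tensor products}\label{sec:twist}

We fix signs as in Corollary \ref{cor:signs}. There are Hermitian unitary matrices $U_{a,z}$, for $a\in[2r]$ and $z\in A$, such that
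\begin{equation}\label{eq:comm}
U_{a,z}U_{b,w}=f_{ab}(z-w)\,U_{b,w}U_{a,z}\qquad(a\neq b).
\end{equation}
Indeed, take one qubit for each pair $(a,z)$. Let $U_{a,z}$ act as Pauli $X$ on this qubit, and as Pauli $Z$ on each qubit $(b,w)$ with $b<a$ and $f_{ab}(z-w)=-1$.

For a finite set $E$, the group $A$ acts on $A^E$ by adding the same element to all coordinates. An \emph{invariant sign} is a function $A^E\to\{\pm1\}$ that is constant on orbits. Every sign that arises from (\ref{eq:comm}) by reordering a product is invariant. We define the space of \emph{covariant} functions
\[
\cV_E=\{u:A^E\to\cM_p\;|\;u(\bx+t)=\alpha_t(u(\bx))\ \text{for all }\bx,t\},\qquad
\langle u,v\rangle=\frac1p\sum_\bx\tr[u(\bx)^*v(\bx)] .
\]
Its dimension is $p^{2|E|}$. This includes $\cV_\emptyset=\C\1$. The map $u\mapsto u^*$ is antiunitary on $\cV_E$. Because invariant matrices are scalar,
\begin{equation}\label{eq:scalar}
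\sum_\bx u(\bx)^*v(\bx)=\langle u,v\rangle\,\1 .
\end{equation}

\begin{lemma}[Factorization]\label{lem:fact}
Let $E,F$ be disjoint and let $\varsigma$ be an invariant sign on $A^{E\cup F}$. Then $u\otimes v\mapsto\varsigma(\bx,\by)\,u(\bx)v(\by)$ defines a unitary map $\cV_E\otimes\cV_F\to\cV_{E\cup F}$.
\end{lemma}

\begin{pf}
The map preserves inner products by (\ref{eq:scalar}), and the dimensions agree.
\end{pf}

For each $a\in[2r]$ let $(c_{a,z})_{z\in A}$ be bounded Hermitian operators acting on the $a$-th factor of a $2r$-fold tensor product. Put $Y_{a,z}=U_{a,z}\otimes c_{a,z}$. These operators also satisfy (\ref{eq:comm}). A \emph{transversal} is a set $S\subset[2r]$ with exactly one element in each of the $r$ pairs $\{2i-1,2i\}$. Let
\[
\cV=\bigoplus_{S\text{ transversal}}\cV_S,\qquad B=\dim\cV=2^rp^{2r}.
\]
For $M=(M_S)_S\in\cV$ define
\begin{equation}\label{eq:K}
K(M)=\sum_S\sum_{\bz\in A^S}M_S(\bz)\otimes\prod_{a\in S}Y_{a,z_a}.
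\end{equation}
Products over subsets of $[2r]$ are always taken in increasing order.

\begin{aside}
{\bf The two twists.} Random commutation signs make tensor factors behave like free ones, as in Speicher's central limit theorem \cite{Spe}. They help only when the coefficients are spread over many values of $z$. Passing to the invariant elements of a tensor product with $\cM_p$ is a second twist, a finite version of Rieffel's deformation \cite{Rie}, which is diagonal in the Fourier basis. The mixing property (\ref{eq:mix}) expresses that no choice of coefficients escapes both.
\end{aside}

The twists preserve the linear dependencies that come from commutativity.

\begin{proposition}[Few products]\label{prop:dim}
For every choice of the $c_{a,z}$, the operators $K(M)K(M')^*$ with $M,M'\in\cV$ span a space of dimension at most $(3/4)^rB^2$.
\end{proposition}

\begin{pf}
For a word $(a_1,\ldots,a_{2r})$ in the alphabet $[2r]$, consider the space of all operators
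\[
\sum_{\bz\in A^{2r}}u(\bz)\otimes Y_{a_1,z_1}\cdots Y_{a_{2r},z_{2r}}
\]
with covariant $u$. It has dimension at most $p^{4r}$. Exchanging two adjacent distinct letters permutes the arguments of $u$ and multiplies $u$ by an invariant sign. So the space depends only on the multiset of letters.

The operator $K(M)K(M')^*$ is a sum of elements of such spaces, where the multiset is the union of two transversals. From each pair $\{2i-1,2i\}$ this multiset contains the first element twice, the second twice, or both once. The total dimension is thus at most $3^rp^{4r}=(3/4)^rB^2$.
\end{pf}

We now take $c_{a,z}=\ell_{a,z}+\ell_{a,z}^*$, where $\ell_{a,z}$ is $\ell_z$ acting on the $a$-th factor of $\mathcal F^{\otimes2r}$. Then $Y_{a,z}=\Lambda_{a,z}+\Lambda_{a,z}^*$ with $\Lambda_{a,z}=U_{a,z}\otimes\ell_{a,z}$. Relation (\ref{eq:comm}) holds for the $\Lambda_{a,z}$, also when either factor is replaced by its adjoint. For fixed $E\subset[2r]$, the operators $\Lambda_{E,\bx}=\prod_{a\in E}\Lambda_{a,x_a}$ are isometries with mutually orthogonal ranges. For $u\in\cV_E$ put
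\[
L_E(u)=\sum_\bx u(\bx)\otimes\Lambda_{E,\bx}.
\]
By (\ref{eq:scalar}),
\begin{equation}\label{eq:cuntz}
L_E(u)^*L_E(v)=\langle u,v\rangle\,\1 .
\end{equation}

\begin{lemma}[Almost orthogonal ranges]\label{lem:orth}
Let $E,F\subset[2r]$ be distinct sets of equal size. Then $\|L_E(u)^*L_F(v)\|\leq\delta\|u\|\|v\|$ for all $u\in\cV_E$ and $v\in\cV_F$.
\end{lemma}

\begin{pf}
Let $C=E\cap F$ and let $(e_i)$ be an orthonormal basis of $\cV_C$. By Lemma \ref{lem:fact} we can write
\[
L_E(u)=\sum_iL_C(e_i)L_{E\setminus C}(u_i),\qquad L_F(v)=\sum_iL_C(e_i)L_{F\setminus C}(v_i),
\]
with $\sum_i\|u_i\|^2=\|u\|^2$ and $\sum_i\|v_i\|^2=\|v\|^2$. By (\ref{eq:cuntz}), $L_E(u)^*L_F(v)=\sum_iL_{E\setminus C}(u_i)^*L_{F\setminus C}(v_i)$. The Cauchy--Schwarz inequality therefore reduces the claim to disjoint non-empty sets $E,F$.

For these, (\ref{eq:comm}) gives
\[
L_E(u)^*L_F(v)=\sum_{\bx,\by}m_{\by\bx}\otimes\Lambda_{F,\by}\Lambda_{E,\bx}^*,\qquad
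m_{\by\bx}=u(\bx)^*v(\by)\prod_{a\in E,\,b\in F}f_{ab}(x_a-y_b).
\]
The norm of this operator is at most that of the block matrix $(m_{\by\bx})$. Split its columns and rows into orbits $\bx_0+A$ and $\by_0+A$. The two orbits contribute $p\|P\|_2^2$ to $\|u\|^2$ and $p\|Q\|_2^2$ to $\|v\|^2$, where $P=u(\bx_0)^*$ and $Q=v(\by_0)$. The squared norm of a block matrix is at most the sum of the squared norms of its blocks. It thus suffices to show that the block $m$ belonging to one pair of orbits satisfies
\begin{equation}\label{eq:block}
\|m\|\leq\delta\,p\,\|P\|_2\|Q\|_2 .
\end{equation}

Without changing its norm, we let $m$ act by left multiplication on functions $\xi:A\to\cM_p$, normed by $\|\xi\|^2=\sum_z\|\xi(z)\|_2^2$:
\[
(m\xi)(w)=\sum_z\sigma(z-w)\,\alpha_z(P)\,\alpha_w(Q)\,\xi(z).
\]
Here $\sigma$ is $\delta$-mixing by Corollary \ref{cor:signs}. The operator $m$ commutes with the unitary representation $(\tau_t\xi)(z)=\alpha_t(\xi(z-t))$ of $A$. Its norm is therefore attained on a joint eigenspace of the $\tau_t$. Such an eigenspace consists of the functions $\xi_X(z)=p^{-1}\chi(z)\alpha_z(X)$, $X\in\cM_p$, for one character $\chi$. We have $\|\xi_X\|=\|X\|_2$ and
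\[
\langle\xi_{X'},m\,\xi_X\rangle=\sum_t\sigma(t)\chi(t)\tr\big[X'^*\alpha_t(P)\,Q\,\alpha_t(X)\big].
\]
Now (\ref{eq:block}) follows from (\ref{eq:mix}).
\end{pf}

The next proof follows the usual proof of Haagerup's inequality \cite{Haa,Buc} in sorting terms by the number of creation operators. Lemma \ref{lem:orth} takes the place of freeness.

\begin{proposition}[Haagerup-type inequality]\label{prop:haag}
For semicircular $c_{a,z}$ as above, $\|K(M)\|\leq3(r+1)\|M\|$ for all $M\in\cV$.
\end{proposition}

\begin{pf}
Let $\|M\|=1$. For $0\leq j\leq r$ let $\cP_j=\bigoplus_E\cV_E$, where $E$ runs over the $j$-element sets contained in some transversal. There are at most $3^r$ such sets. For $u\in\cP_j$ put $L(u)=\sum_EL_E(u_E)$.

For an orthonormal family $u_1,\ldots,u_k$ in $\cP_j$, the row operator $\mathbf L=[L(u_1),\ldots,L(u_k)]$ satisfies
\begin{equation}\label{eq:row}
\|\mathbf L\|^2\leq3^r,\qquad\text{and}\qquad\|\mathbf L\|^2\leq2\quad\text{if }k\leq18^r .
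\end{equation}
For the first bound, complete the family to an orthonormal basis. The sum $\sum_iL(u_i)L(u_i)^*$ over a basis is independent of the basis, and by (\ref{eq:cuntz}) it is a sum of one projection for each $E$. For the second, (\ref{eq:cuntz}) and Lemma \ref{lem:orth} give $\|L(u_i)^*L(u_l)-\delta_{il}\1\|\leq3^r\delta$. Hence $\|\mathbf L^*\mathbf L\|\leq1+k\,3^r\delta\leq2$ by (\ref{eq:param}).

Insert $Y=\Lambda+\Lambda^*$ in (\ref{eq:K}) and move the adjoints to the right. No index $a$ occurs twice in a product, so this only produces invariant signs. We obtain $K(M)=\sum_{j=0}^rK^{(j)}$ with
\[
K^{(j)}=\sum_{E,F}\sum_{\bx,\by}\varsigma_{EF}(\bx,\by)\,M_{E\cup F}(\bx,\by)\otimes\Lambda_{E,\bx}\Lambda_{F,\by}^* ,
\]
where $|E|=j$, $|F|=r-j$ and $E\cup F$ is a transversal. Choose an orthonormal basis $(e^E_i)$ of each $\cV_E$. By Lemma \ref{lem:fact},
\[
\varsigma_{EF}(\bx,\by)\,M_{E\cup F}(\bx,\by)=\sum_{i,l}N^{EF}_{il}\,e^E_i(\bx)\,e^F_l(\by)^*,\qquad\|N^{EF}\|_2=\|M_{E\cup F}\| ,
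\]
for a scalar matrix $N^{EF}$. Put $N^{EF}=0$ if $E\cup F$ is not a transversal. These blocks form an operator $N:\cP_{r-j}\to\cP_j$. If $N=\sum_i\mu_i|u_i\rangle\langle v_i|$ is a singular value decomposition, then
\begin{equation}\label{eq:svd}
K^{(j)}=\sum_i\mu_i\,L(u_i)L(v_i)^* .
\end{equation}

Let $J\subset[r]$ be the set of pairs that $E$ meets. The block $N^{EF}$ vanishes unless $F$ meets exactly the other pairs. So $N$ is a direct sum of $\binom rj$ operators, one for each $J$. Every transversal occurs exactly once in each of them, so each has Hilbert--Schmidt norm $1$. Therefore $\|N\|\leq1$ and $\|N\|_2^2\leq2^r$, and at most $18^r$ singular values exceed $3^{-r}$.

By the second bound in (\ref{eq:row}), the terms of (\ref{eq:svd}) with $\mu_i>3^{-r}$ sum to an operator of norm at most $2$. By the first bound, the other terms sum to an operator of norm at most $3^r\cdot3^{-r}=1$. Thus $\|K^{(j)}\|\leq3$.
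\end{pf}

\begin{theorem}[Small norms and few products]\label{thm:matrices}
For every sufficiently large $r$ and $B=2^{100r^2+r}$, there are square matrices $K_1,\ldots,K_B$ such that
\begin{enumerate}
\item[(a)] $\|\sum_bv_bK_b\|\leq4(r+1)\|v\|$ for all $v\in\C^B$;
\item[(b)] $\sum_bK_b^*K_b\geq(B/2)\,\1$;
\item[(c)] the products $K_bK_c^*$ span a space of dimension at most $(3/4)^rB^2$.
\end{enumerate}
\end{theorem}

\begin{pf}
We replace the $2r$ semicircular families by Hermitian matrices, one family at a time. At the $a$-th step, $K(M)$ is a polynomial in the $a$-th family whose coefficients lie in a minimal tensor product of matrix algebras and semicircular algebras, which is exact. Apply Theorem \ref{thm:HT} to these polynomials, for $M$ in a sufficiently fine finite net of the unit sphere of $\cV$, and to the polynomial $4p^2-\sum_zs_z^2$. The norm of the linear map $M\mapsto K(M)$ then increases by an arbitrarily small amount. By Proposition \ref{prop:haag} and (\ref{eq:sumsq}), we end with matrices $c_{a,z}$ for which
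\[
\|K(M)\|\leq4(r+1)\|M\|\qquad\text{and}\qquad\sum_zc_{a,z}^2\geq(p-2)^2\,\1 .
\]
Let the $K_b$ be the images of an orthonormal basis of $\cV$. This gives (a), and (c) is Proposition \ref{prop:dim}.

For (b) we choose the basis. The functions $z\mapsto p^{-1}\chi_k(z)W_k$, $k\in A$, form an orthonormal basis of $\cV_{\{a\}}$. By Lemma \ref{lem:fact}, their ordered products form an orthonormal basis of $\cV_S$. The corresponding $K_b$ are the products $\prod_{a\in S}X_{a,k_a}$, where $X_{a,k}=p^{-1}\sum_z\chi_k(z)W_k\otimes Y_{a,z}$. Orthogonality of characters gives
\[
\sum_kX_{a,k}^*X_{a,k}=\1\otimes\sum_zY_{a,z}^2\geq(p-2)^2\,\1 .
\]
Using this $r$ times for each transversal, we get $\sum_bK_b^*K_b\geq2^r(p-2)^{2r}\,\1\geq(B/2)\,\1$.
\end{pf}

\section{Channels of small projective diameter}\label{sec:diam}

Following \cite{HW}, we pair a channel with its complex conjugate.

\begin{proposition}[Min-entropy vs.~rank]\label{prop:T0}
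With $r,B$ as in Theorem \ref{thm:matrices}, let $h=B/(32(r+1)^2)$. There are a channel $T_0$ with output dimension $B$ and a pure state $\psi$ such that
\[
\|T_0(\rho)\|\leq1/h\ \text{ for all states }\rho,\qquad
\rank\,(T_0\otimes\bar T_0)(\psi)\leq2^{10}(r+1)^4(3/4)^r\,h^2 .
\]
\end{proposition}

\begin{pf}
Let $G=\sum_bK_b^*K_b$. Define $T_0$ by applying the isometry $\xi\mapsto\sum_b|b\rangle\otimes K_bG^{-1/2}\xi$ and discarding the second factor. For unit vectors $\xi$ and $v$, properties (a) and (b) give
\[
\langle v|T_0(|\xi\rangle\langle\xi|)|v\rangle=\Big\|\sum_b\bar v_bK_bG^{-1/2}\xi\Big\|^2\leq\frac{32(r+1)^2}B .
\]
Let $\psi$ be the pure state proportional to $(G^{1/2}\otimes\bar G^{1/2})\sum_i|ii\rangle$. The isometries of $T_0$ and $\bar T_0$ map this vector to
\[
\sum_{b,c}|bc\rangle\otimes(K_bK_c^*\otimes\1)\sum_i|ii\rangle .
\]
The rank of the output equals the Schmidt rank of this vector between output and environment. That is the dimension bounded in (c).
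\end{pf}

Next we add independent noise, just enough to make all single-use outputs flat. This is the standard construction of randomizing maps \cite{HLSW,Aub}, except that the min-entropy already present reduces the amount of noise needed.

\begin{theorem}[Flat outputs and a thin tensor square]\label{thm:thin}
For every $0<\theta\leq1/2$ there are a channel $T_1$ with output dimension $d_1=2^{O(\log^2(1/\theta))}$ and a pure state $\psi$ such that
\[
\|d_1T_1(\rho)-\1\|\leq\theta\ \text{ for all states }\rho,\qquad
\rank\,(T_1\otimes\bar T_1)(\psi)\leq\theta\,d_1^2 .
\]
\end{theorem}

\begin{pf}
Take $T_0$ and $\psi$ from Proposition \ref{prop:T0}. Put $d_1=B^2$, $\eta=\theta/2$ and $m=\lceil36d_1/(h\eta^2)\rceil\leq148d_1/(h\theta^2)$. Let $V_1,\ldots,V_m:\C^B\to\C^{d_1}$ be independent Haar-distributed isometries, and define
\[
T_1(\rho)=\frac1m\sum_{i=1}^mV_iT_0(\rho)V_i^* .
\]
For every choice of the $V_i$,
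\[
\rank\,(T_1\otimes\bar T_1)(\psi)\leq m^2\rank\,(T_0\otimes\bar T_0)(\psi)\leq148^2\,2^{10}(r+1)^4(3/4)^r\,\theta^{-4}d_1^2 .
\]
This is at most $\theta d_1^2$ for a suitable $r=O(\log(1/\theta))$.

It remains to show that the outputs are flat with positive probability. Let $\cO$ be the set of output states of $T_0$. Fix $\omega\in\cO$, with eigenvalues $\omega_j\leq1/h$, and a unit vector $\phi\in\C^{d_1}$. The variable $X=d_1\langle\phi|V_1\omega V_1^*|\phi\rangle$ has the law of the conditional expectation of $\sum_j\omega_j|g_j|^2$ given $g/\|g\|$, where $g$ is a standard complex Gaussian vector in $\C^{d_1}$. By Jensen's inequality, for $|\lambda|\leq h/2$,
\[
\Ex\,e^{\lambda X}\leq\prod_j(1-\lambda\omega_j)^{-1}\leq e^{\lambda+\lambda^2/h}.
\]
Consider the bilinear form
\[
\Phi(\omega,P)=\frac{d_1}m\sum_i\tr[PV_i\omega V_i^*]-\tr[\omega]\tr[P].
\]
Chernoff's bound with $\lambda=\pm h\eta/2$ shows that $|\Phi(\omega,|\phi\rangle\langle\phi|)|>\eta$ has probability at most $2e^{-mh\eta^2/4}\leq2e^{-9d_1}$.

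The real span of $\cO$ has dimension at most $B^2=d_1$. Give it the norm whose unit ball is ${\rm conv}(\cO\cup-\cO)$. In this norm $\cO$ has a $1/4$-net with at most $9^{d_1}$ points. The unit sphere of $\C^{d_1}$ has a $1/8$-net with at most $17^{2d_1}$ points, which gives a $1/4$-net of the pure states in trace norm. Since $2\cdot9^{d_1}17^{2d_1}e^{-9d_1}<1$, we can choose the $V_i$ so that $|\Phi|\leq\eta$ on the product of the two nets.

Let $\Sigma$ be the supremum of $|\Phi|$ over $\cO$ and all pure states. By bilinearity, $\Sigma$ also bounds $|\Phi|$ on the product of the two unit balls. Approximating each argument by a net point gives $\Sigma\leq\eta+\Sigma/4+\Sigma/4$. Hence $\Sigma\leq\theta$, as required.
\end{pf}

\section{Operational consequences}\label{sec:op}

\begin{aside}
{\bf Idea of the protocol.} A state of small relative rank with flat marginals is made almost orthogonal to itself by a random local unitary. So if $T_1$ is followed by one of several fixed unitaries, the choice is invisible in a single use, but can be read off when $\psi$ is sent through $T_1\otimes\bar T_1$. We let the channel encrypt a data register with a quantum one-time pad \cite{AMTW} and record the key in this choice. Channels whose own random choices can be undone with the help of entanglement also appear in \cite{LWZG,SS}.
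\end{aside}

\begin{theorem}[Quantum communication at vanishing diameter]\label{thm:main}
For every $n\geq1$ there is a channel $T$ with output dimension $d=2^{O(n^2)}$ such that:
\begin{enumerate}
\item[(a)] $T$ satisfies (\ref{eq:flat}), and $\Delta(T)\leq2^{-n}$;
\item[(b)] there are an isometric encoding $\mathcal E$ of $n$ qubits and a decoding channel $\mathcal D$ with
\[
\big\|\mathcal D\circ(T\otimes T)\circ\mathcal E-\id\big\|_\diamond\leq2^{-n};
\]
\item[(c)] $T\otimes T$ has an output state of rank at most $2^{-n}d^2$.
\end{enumerate}
\end{theorem}

\begin{pf}
Let $D=2^n$, and apply Theorem \ref{thm:thin} with $\theta=2^{-8n-5}$. Let $\omega=(T_1\otimes\bar T_1)(\psi)$. Its second marginal $\omega'$ is an output of $\bar T_1$, so $\|\omega'\|\leq2/d_1$.

\emph{Reading the key.} Let $R_k$, $k\in[D^2]$, be independent Haar unitaries on $\C^{d_1}$. Put $\omega_k=(R_k\otimes\1)\omega(R_k\otimes\1)^*$ and let $\Pi_k$ be its support projection. For $k\neq l$,
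\[
\Ex\tr[\Pi_l\omega_k]=\Ex\tr[\Pi_l(\1/d_1\otimes\omega')]\leq2\theta .
\]
Fix the $R_k$ so that $\sum_{k\neq l}\tr[\Pi_l\omega_k]\leq2D^4\theta$. Measure $\Pi_1,\Pi_2,\ldots$ in turn and report the first index that gives a positive answer, or $1$ if none does. The event that the first positive answer is $k$ has Kraus operator $Q_k=\Pi_k(\1-\Pi_{k-1})\cdots(\1-\Pi_1)$. Telescoping the product and using $\Pi_k\omega_k=\omega_k$, we find
\[
\|(\1-Q_k)\omega_k^{1/2}\|_2\leq\sum_{l<k}\sqrt{\tr[\Pi_l\omega_k]}\leq D^3\sqrt{2\theta}=2^{-n-2}.
\]
So on $\omega_k$ the measurement reports $k$ with probability at least $(1-2^{-n-2})^2\geq1-2^{-n-1}$.

\emph{The channel.} Let $P_k$, $k\in[D^2]$, be the $n$-qubit Pauli operators. Define two channels that act on a data register $\C^D$ together with the input of $T_1$:
\[
T'(\rho)=\frac1{D^2}\sum_k(P_k\otimes R_k)\,(\id\otimes T_1)(\rho)\,(P_k\otimes R_k)^*,\qquad
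T''(\rho)=\frac{\1}D\otimes\bar T_1(\tr_{\C^D}\rho).
\]
The channel $T$ has one further input qubit. It measures this qubit, applies $T'$ on outcome $0$ and $T''$ on outcome $1$, and discards the outcome. Its output dimension is $d=Dd_1$.

\emph{Proof of (a).} Write $T_1(X)=\tr[X]\,\1/d_1+\Theta(X)$. Then $\|\Theta(X)\|\leq\theta\|X\|_1/d_1$ for Hermitian $X$, and so $\|\Theta(X)\|\leq2\theta\|X\|_1/d_1$ for all $X$. Let $\rho$ be a pure state with Schmidt decomposition $\sum_i\sqrt{\lambda_i}\,e_i\otimes\xi_i$. Then $(\id\otimes\Theta)(\rho)$ has blocks $\sqrt{\lambda_i\lambda_j}\,\Theta(|\xi_i\rangle\langle\xi_j|)$, and hence norm at most $2\theta/d_1$. The Pauli average sends the remaining part of $(\id\otimes T_1)(\rho)$ to $\1/d$. Therefore
\[
\|d\,T'(\rho)-\1\|\leq2D\theta\leq2^{-n-3}.
\]
The same bound holds for $T''$. By convexity it holds for $T$ on all states. The diameter bound follows from (\ref{eq:diam}).

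\emph{Proof of (b) and (c).} Select $T'$ in the first use and $T''$ in the second. Put the message $\rho$ into the first data register, a fixed pure state into the second, and $\psi$ into the inputs of $T_1$ and $\bar T_1$. Up to the order of the factors, the output is
\[
\frac1{D^2}\sum_kP_k\rho P_k^*\otimes\frac{\1}D\otimes\omega_k .
\]
For pure $\rho$ its rank is at most $D^3\theta d_1^2\leq2^{-n}d^2$, which proves (c). The decoder performs the above measurement, applies $P_l^*$ to the first data register if $l$ is reported, and discards everything else. The resulting channel is a Pauli channel that applies the identity with probability at least $1-2^{-n-1}$. This proves (b).
\end{pf}

We write $\chi$ for the Holevo information and $C\geq P\geq Q$ for the classical, private and quantum capacities. A channel is \emph{$(\varepsilon,\delta)$-locally differentially private} \cite{HRF} if $\tr[ET(\rho)]\leq e^\varepsilon\tr[ET(\sigma)]+\delta$ for all states $\rho,\sigma$ and all $0\leq E\leq\1$.

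\begin{corollary}[One use vs.~two uses]\label{cor:main}
The channel $T$ of Theorem \ref{thm:main} has the following properties.
\begin{enumerate}
\item[(a)] $\chi(T)\leq2^{-n}$, whereas $C(T)\geq P(T)\geq Q(T)\geq n/2-1$.
\item[(b)] $\eta_1(T)\leq\tanh[\Delta(T)/4]\leq2^{-n-2}$, whereas $\eta_1(T\otimes T)\geq1-2^{-n}$ and $\Delta(T\otimes T)=\infty$.
\item[(c)] $T$ is $(2^{-n},0)$-locally differentially private. If $T\otimes T$ is $(\varepsilon,\delta)$-locally differentially private, then $\delta\geq1-(1+e^\varepsilon)2^{-n-1}$.
\item[(d)] Inequality (\ref{eq:cross}) holds for all $q,q'\in[0,\infty]$.
\end{enumerate}
In particular, for every $\varepsilon>0$ the quantum capacity is unbounded on the set of channels with $\Delta(T)\leq\varepsilon$.
\end{corollary}

\begin{pf}
By (\ref{eq:flat}), $H_{q'}^{\min}(T)\geq H_\infty^{\min}(T)\geq\log d-2^{-n}$. This gives $\chi(T)\leq2^{-n}$. Together with $H_q^{\min}(T\otimes T)\leq H_0^{\min}(T\otimes T)\leq2\log d-n$, it gives (d).

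The error distribution of the Pauli channel $\mathcal D\circ(T\otimes T)\circ\mathcal E$ has entropy at most $1+2n\,2^{-n-1}\leq2$. Its coherent information at the maximally mixed input is therefore at least $n-2$. The quantum coding theorem \cite{Dev} yields $2Q(T)\geq n-2$, which completes (a).

Encode two orthogonal messages, decode, and test for the first. The test accepts with probability at least $1-2^{-n-1}$ on one input and at most $2^{-n-1}$ on the other. This gives the bounds on $\eta_1(T\otimes T)$ and on $\delta$. The channel $T\otimes T$ has both singular and invertible outputs, so its diameter is infinite. The single-use statements in (b) and (c) follow from (\ref{eq:RKW}) and $\Delta(T)\leq2^{-n}$.
\end{pf}

\begin{aside}
{\bf Doeblin's condition.} With $x=2^{-n-3}$, Eq.~(\ref{eq:flat}) lets us write $T(\rho)=(1-x)\tr[\rho]\,\1/d+x\,\mathcal P(\rho)$ for a positive trace-preserving map $\mathcal P$. Classically this would mean that the input is replaced by noise with probability $1-x$. The corresponding lower bound on $T\otimes T$ would follow if $\mathcal P\otimes\mathcal P$ were positive, a property studied in \cite{MRW}. Theorem \ref{thm:main} shows that without such an assumption the probabilistic reading can fail almost completely.
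\end{aside}

\section{Conclusion}\label{sec:concl}

The projective diameter controls a single use of a channel and its iterates \cite{Bir,RKW}. It also controls parallel uses on separable inputs, since bounds like (\ref{eq:flat}) multiply on product states. We have shown that on entangled inputs it gives no dimension-independent control over communication, already for two uses. Bounds on capacities, on privacy or on the contraction of local noise therefore need a hypothesis that goes beyond the size of the set of single-use outputs.

The construction has several limitations. It is probabilistic, and we have not estimated the input dimension, which comes from Theorem \ref{thm:HT}. The number of transmitted qubits is of order $\sqrt{\log d}$, and we do not know whether a constant fraction of $\log d$ is possible. The error is exponentially small but not zero, and we do not know whether channels of vanishing diameter can have positive zero-error capacity. Finally, it would be interesting to decide whether, for each $k$, the diameter of $T^{\otimes k}$ can be arbitrarily small while $T^{\otimes(k+1)}$ transmits reliably.

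\end{document}
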